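# The surface term in the expected length of a random Euclidean minimum matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** The expected length of a minimum matching of $n$ uniform points in the $d$-dimensional unit cube is asymptotic to $\beta n^{1-1/d}$. Partition arguments bound the boundary correction, but they do not show that it has a limit. We prove that for every $d\ge3$ the expected length equals $\beta n^{1-1/d}+2d\gamma\, n^{1-2/d}+o(n^{1-2/d})$ with $\gamma>0$. The same constant $\gamma$ gives the correction in every convex polytope, where it is proportional to the surface area. The main step shows that if two point sets agree inside a large cube, their optimal matchings differ along few long alternating paths.

## 1. Introduction

The length of an optimal graph on random points is a classical subject in geometric probability. Beardwood, Halton and Hammersley (1959) showed that the shortest tour through $n$ uniform points in $[0,1]^d$ has length asymptotic to a constant times $n^{1-1/d}$. The same law holds for the minimum matching (Papadimitriou, 1978; Steele, 1981; Rhee, 1993). See Steele (1997) and Yukich (1998) for reviews.

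Much less is known about the next term. Rates of convergence of the mean were obtained by Jaillet (1992), Alexander (1994), Redmond and Yukich (1994) and Koo and Lee (2007). For Poisson samples, comparing the optimum with a sum over subcubes gives an error $O(n^{1-2/d})$, the order of the contribution of the boundary. For the planar tour, Rhee (1994) showed that the error stays between two positive constants. These results determine at best the order of the error. To our knowledge, whether the normalized error converges has remained open for the matching in every dimension $d\ge2$.

Recently, Su (2026) proved Gaussian limits for the planar tour and matching, centered at their exact means. The analogous question about the mean for spin glasses is the existence of the surface pressure (Contucci and Graffi, 2004). It is listed as open at low temperature by Wang, Zhu and Chueng (2026).

To see the difficulty, cut a large cube in two and match the halves separately. The expected loss is at most of the order of the area of the cut. For a surface term to exist, the loss per unit area should not depend on the distant parts of the domain. However, adding one point changes the parity of every set containing it, and may reroute the matching along a very long path. Distant boundaries could therefore interact through a positive density of such paths.

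In this work we rule out that possibility. For every $d\ge3$ we prove the following.

1. If two point sets share the Poisson points of a cube of side $w$, their optimal matchings differ along $o(w^{d-1})$ long paths in expectation, uniformly in the points outside the cube (Theorem 3.1).
2. The loss per unit area caused by a cut converges to a constant $2\gamma>0$ (Theorem 4.1).
3. In every convex polytope, the expected length has a two-term expansion whose second term is $\gamma$ times the surface area, suitably scaled. This holds for Poisson samples and for fixed sample sizes (Theorems 5.2 and 5.3).

Overlaying two ground states and perturbing the disorder locally is an idea of Newman and Stein (2001) for spin glasses. Krishnan and Ray (2024) used it for the monomer–dimer model, where an alternating path can end at an unmatched vertex. This is not possible for perfect matchings, and we use the odd-cut duality of Edmonds and Johnson (1973) instead. We also use the norm-decrement argument behind the mean ergodic theorem, and dissections in the style of Hadwiger (1957).

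Section 2 collects notation and elementary bounds. Section 3 studies the overlay of two optimal matchings, and Section 4 determines the cost of a cut. The expansions are derived in Section 5. Two routine estimates are proved in Appendix A.

## 2. Notation and preliminaries

### 2.1 Basic notation

Fix $d\ge3$. A *matching* of a finite set $X\subset\mathbb R^d$ consists of $\lfloor |X|/2\rfloor$ disjoint pairs, viewed as segments. Write $\operatorname{len}(M)$ for its total length and $f(X)$ for the minimum. A matching attaining the minimum is *optimal*.

Let $\mathcal P$ be a Poisson process of intensity one on $\mathbb R^d$, and put $F(A)=\mathsf E f(\mathcal P\cap A)$. From the first-order theory we use only the existence of the finite limit
$$\beta=\lim_{L\to\infty}L^{-d}F([0,L]^d)\tag{2.1}$$
(Yukich, 1998).

A *polytope* is a compact convex polytope with nonempty interior. Its volume is $|\Omega|$ and its surface area is $\operatorname{Per}(\Omega)$. Volume within a hyperplane is written $|\cdot|_{d-1}$, and $\triangle$ denotes symmetric difference. Constants $C,c>0$ depend only on $d$ and on their subscripts.

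### 2.2 Elementary bounds

A *chain* is a finite family of segments. Its *boundary* is the set of points that are endpoints of an odd number of them. By the triangle inequality, a chain with boundary $Z$ has length at least $f(Z)$. Also $f(Z)\le f(Z\triangle\{z\})$ for every $z$ when $|Z|$ is odd. Superposing optimal matchings therefore gives, for $X$ and $Y$ in a set of diameter $r$,
$$f(X\triangle Y)\le f(X)+f(Y)+r.\tag{2.2}$$
The term $r$ is needed only when both sets are odd.

Any $n$ points in an $m$-dimensional cube of side $r$, with $m\in\{d-1,d\}$, lie on a path of length at most
$$Cr\,n^{1-1/m}\tag{2.3}$$
(Steele, 1997). The same bound then holds for their minimum matching.

**Lemma 2.1.** *Let $M$ be an optimal matching.*

*(a) A chain of subsegments of distinct edges of $M$, with boundary $Z$, has length at most $f(Z)$.*

*(b) At most $C(w/t)^d$ edges of $M$ meet a given cube of side $w$ in length at least $t$. These intersections have total length at most $Cw^dt^{1-d}$.*

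*Proof.* Replacing the subsegments by an optimal matching of $Z$ leaves the boundary of $M$ unchanged, so it cannot shorten $M$. This proves (a). If there are $n$ intersections in (b), then (a) and (2.3) bound their total length by $Cwn^{1-1/d}$. Since that length is at least $nt$, both claims follow. ∎

**Lemma 2.2.** *Let $\Lambda$ be a cube, $X=\mathcal P\cap\Lambda$, and $Y$ a fixed finite set outside $\Lambda$. Almost surely, all optimal matchings of $X\cup Y$ have the same edges at the points of $X$.*

*Proof.* Suppose two pairings treat $x\in X$ differently. As a function of $x$, the difference of their lengths is a constant plus either $\pm|x-a|$ or $|x-a|-|x-a'|$ with $a\ne a'$. These functions have null level sets. ∎

This is the usual general-position argument; compare Holroyd, Janson and Wästlund (2022, Proposition 9).

### 2.3 Odd cuts

A pair *leaves* a set $S$ if exactly one of its points is in $S$. The next lemma is the min–max theorem of Edmonds and Johnson (1973) for $T$-joins, applied to the complete graph on $T=X$.

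**Lemma 2.3.** *If $|X|$ is even, there are weights $y_S\ge0$, indexed by the odd sets $S\subset X$ with $|S|\le|X|/2$, such that*
$$\sum_S y_S=f(X),\qquad \sum_{S:\ xz\text{ leaves }S}y_S\le|x-z|\quad\text{for all }x,z\in X.$$

**Lemma 2.4.** *If in addition $X$ lies in a cube of side $w$, then $\sum_{|S|>k}y_S\le Cw(|X|/k)^{1-1/d}$ for every integer $k\ge1$.*

*Proof.* Keep each point independently with probability $1/k$, and join the kept points by a path as in (2.3). If $|S|>k$, then $S$ and its complement both contain kept points with probability at least $(1-e^{-1})^2$. In that case some edge of the path leaves $S$. By Lemma 2.3, the total weight of the sets left by the path is at most its length. Take expectations and apply Jensen's inequality. ∎

## 3. The overlay of two optimal matchings

Let $\Lambda=[-w/2,w/2]^d$ and $X=\mathcal P\cap\Lambda$, and let $Y,Y'$ be fixed finite sets disjoint from $\Lambda$. Let $M$ and $M'$ be optimal matchings of $X\cup Y$ and $X\cup Y'$.

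The components of the graph $M\triangle M'$ are alternating paths and cycles. Call a component *long* if, as a polygonal curve, it meets both $[-w/6,w/6]^d$ and the complement of $\Lambda$. Let $N$ be the number of long components, maximized over $M$ and $M'$ in case of ties.

**Theorem 3.1.** *As $w\to\infty$, $\ \sup_{Y,Y'}\mathsf E N=o(w^{d-1})$.*

The proof compares two facts about alternating sums of edge lengths along a path. These sums spread out, because each point can be moved. On the other hand, duality keeps them bounded wherever another path is nearby. Throughout this section, $o(\cdot)$ refers to $w\to\infty$ and is uniform in $Y,Y'$.

### 3.1 Reduction to the cube

Let $M_{\rm in}$ be the set of edges of $M$ with both ends in $X$, and let $X_{\rm out}$ be the set of points of $X$ that it does not cover. Put $\hat X=X$ if $|X|$ is even. Otherwise obtain $\hat X$ by adding a fixed corner of $\Lambda$ to $X$.

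Complete $M_{\rm in}$ to a matching $\hat M$ of $\hat X$ by matching the uncovered points optimally. Define $M'_{\rm in}$, $X'_{\rm out}$ and $\hat M'$ in the same way.

**Lemma 3.2.** *We have $\mathsf E|X_{\rm out}|=o(w^d)$ and $\mathsf E[\operatorname{len}(\hat M)-f(\hat X)]=o(w^d)$, and likewise for $M'$.*

*Proof.* By Lemma 2.1(b), at most $1+Cw^{d/2}$ points of $X_{\rm out}$ are at distance at least $\sqrt w$ from $\partial\Lambda$. The expected number of points closer to $\partial\Lambda$ is $O(w^{d-1/2})$. This proves the first claim.

Let $Z\subset\hat X$ be the set not covered by $M_{\rm in}$. Since $M_{\rm in}$ is optimal for the points it covers, (2.2) gives $\operatorname{len}(M_{\rm in})\le f(\hat X)+f(Z)$. Hence
$$\operatorname{len}(\hat M)-f(\hat X)\le 2f(Z)\le Cw(|X_{\rm out}|+1)^{1-1/d},$$
and Jensen's inequality gives the second claim. ∎

Let $m,m'$ be the partner maps of $\hat M,\hat M'$, and let $\tau=m'\circ m$, a permutation of $\hat X$. Define the alternating sums
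$$g(x)=|x-mx|-|mx-\tau x|,\qquad g_j(x)=\sum_{i=0}^{j-1}g(\tau^ix).$$
Put $\Gamma=M_{\rm in}\triangle M'_{\rm in}$. Let $V_k$ be the set of points that are the middle vertex of a simple path of $4k$ edges in $\Gamma$.

### 3.2 The alternating sums spread out

**Lemma 3.3.** *There are numbers $\varepsilon_J\to0$, depending only on $d$, with the following property. For all $J\ge1$, $w\ge1$ and $Y,Y'$, there is a nonrandom integer $1\le\ell\le2^J$ such that*
$$\mathsf E\sum_{x\in V_{2^J}}\frac1{\ell^2}\sum_{j,j'=1}^{\ell}e^{-(g_j(x)-g_{j'}(x))^2/2}\le\varepsilon_Jw^d.\tag{3.1}$$

*Proof.* For $\theta\in\mathbb R$, the operator $(U\varphi)(x)=e^{\mathrm i\theta g(x)}\varphi(\tau x)$ is unitary on $\mathbb C^{\hat X}$ with the Euclidean norm. Put
$$b_\ell=\frac1\ell\sum_{j=1}^\ell U^j\mathbf 1,\qquad b^-_\ell=\frac1\ell\sum_{j=1}^\ell U^{-j}\mathbf 1 .$$
Let $\nu$ be the standard normal law. Since $(U^j\mathbf 1)(x)=e^{\mathrm i\theta g_j(x)}$, the left side of (3.1) equals $\mathsf E\int\sum_{x\in V_{2^J}}|b_\ell(x)|^2\,d\nu(\theta)$.

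*Step 1: the two averages agree at some scale.* We have $b_{2\ell}=(b_\ell+U^\ell b_\ell)/2$, so the parallelogram law gives
$$\|b_\ell-U^{-\ell}b_\ell\|^2=4\|b_\ell\|^2-4\|b_{2\ell}\|^2 .$$
Each coordinate of $U^{-\ell}b_\ell-b^-_\ell$ has modulus at most $2/\ell$. Summing over $\ell=2,4,\dots,2^J$ gives $\sum_\ell\|b_\ell-b_\ell^-\|^2\le11|\hat X|$. Hence one of these values of $\ell$ satisfies
$$\mathsf E\int\|b_\ell-b^-_\ell\|^2\,d\nu\le Cw^d/J.\tag{3.2}$$

*Step 2: dependence on one point.* Let $x\in V_{2^J}$, and put $a=mx$ and $a'=m'x$. These are distinct points of $X$. We claim that
$$b_\ell(x)=e^{\mathrm i\theta|x-a|}B,\qquad b_\ell^-(x)=e^{\mathrm i\theta|x-a'|}B',\tag{3.3}$$
where $B$ and $B'$ are functions of $(\theta,X\setminus\{x\},a,a')$ alone.

By Lemma 2.2, the edges of $M$ at points of $X$, other than $xa$, can be read from any optimal matching of $(X\cup Y)\setminus\{x,a\}$. That set does not involve the position of $x$. The same holds for $M'$ and $a'$. The two alternating walks of $2\ell$ edges starting at $x$ stay in $\Gamma$ and do not return to $x$. So the position of $x$ enters only through their first edges, which proves (3.3). We set $B$ or $B'$ to zero on arguments for which the corresponding walk is undefined.

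*Step 3: the phases rarely agree.* Fix $\rho>0$ and $0<\eta<\pi/2$, and divide $V_{2^J}$ into three classes.

The first class consists of the points with $|x-a|>\rho$ or $|x-a'|>\rho$. It has at most $C(w/\rho)^d$ points, by Lemma 2.1(b).

The second class consists of the remaining points for which $BB'\ne0$ and the two numbers in (3.3) make an angle of at most $\eta$. Define
$$\kappa(\theta,v)=\sup_{\alpha\in\mathbb R}\Big|\Big\{x:\ |x|\le\rho,\ |x-v|\le\rho,\ \operatorname{dist}\big(\theta(|x|-|x-v|)+\alpha,\,2\pi\mathbb Z\big)\le\eta\Big\}\Big|.$$
Apply the Mecke formula (Last and Penrose, 2017) first to $x$, summing over all possible pairs $a,a'$, and then to that pair. The expected size of the second class is at most $w^d\int\kappa(\theta,v)\,dv$.

The function $\kappa$ is at most $C\rho^d$ and vanishes for $|v|>2\rho$. If $\theta\ne0$ and $v\ne0$, it tends to zero with $\eta$, because $|x|-|x-v|$ has null level sets. By dominated convergence, $\iint\kappa\,dv\,d\nu\to0$ as $\eta\to0$ with $\rho$ fixed.

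All other points form the third class. They satisfy $|b_\ell(x)|\sin\eta\le|b_\ell(x)-b^-_\ell(x)|$.

Using $|b_\ell|\le1$ on the first two classes and (3.2) on the third, we bound the left side of (3.1) by
$$w^d\Big(C\rho^{-d}+\iint\kappa\,dv\,d\nu+\frac{C}{J\sin^2\eta}\Big).$$
Let $\varepsilon_J$ be the infimum of the bracket over $\rho$ and $\eta$. Then $\varepsilon_J\to0$. ∎

### 3.3 A potential for the alternating sums

**Lemma 3.4.** *For each integer $k\ge1$ there is a function $h:\hat X\to\mathbb R$ with the following properties.*

*(a) $\sum_x|g(x)-h(x)+h(\tau x)|\le\mathcal E_k$, where $\mathcal E_k$ is a random variable with $\mathsf E\mathcal E_k\le Ck^{-(1-1/d)}w^d+o(w^d)$.*

*(b) If $x,z\in V_k$ lie in different components of $\Gamma$, then $|h(x)|\le|x-z|$.*

*Proof.* Take weights $y_S$ for $\hat X$ from Lemma 2.3. Each odd set is left by an odd number of edges of $\hat M$, and similarly for $\hat M'$. Call $S$ *good* if $|S|\le k$ and both numbers equal one.

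By Lemma 2.3, the sets left by at least three edges of $\hat M$ have total weight at most $(\operatorname{len}(\hat M)-f(\hat X))/2$. The same holds for $\hat M'$.

For a pair $e$, let $c(e)$ be the total weight of the good sets that it leaves. Then $c(e)\le|e|$, and
$$\sum_{e\in\hat M}(|e|-c(e))=\operatorname{len}(\hat M)-f(\hat X)+\sum_{S\text{ not good}}y_S .$$
Together with Lemma 2.4, this gives
$$2\sum_{e\in\hat M}(|e|-c(e))+2\sum_{e\in\hat M'}(|e|-c(e))\le\mathcal E_k,\tag{3.4}$$
where
$$\mathcal E_k=C\big(\operatorname{len}(\hat M)+\operatorname{len}(\hat M')-2f(\hat X)\big)+Cw(|\hat X|/k)^{1-1/d}.$$
Lemma 3.2 gives the stated bound on $\mathsf E\mathcal E_k$.

Let $S$ be good. Let $u,u'\in S$ be the endpoints of the edges of $\hat M$ and $\hat M'$ that leave $S$. Inside $S$, the two matchings form one alternating path from $u$ to $u'$, together with alternating cycles and doubled edges. The path has an even number of edges, zero if $u=u'$.

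Define $\chi_S$ to be $+1,-1,\dots,+1$ along this path and zero elsewhere. For every edge $xz$ of either matching, $\chi_S(x)+\chi_S(z)$ equals one if $xz$ leaves $S$, and zero otherwise. Thus $h=\sum_{S\text{ good}}y_S\chi_S$ satisfies $h(x)+h(z)=c(xz)$ on every such edge. In particular,
$$h(x)-h(\tau x)=c(\{x,mx\})-c(\{mx,\tau x\}),$$
and (a) follows from (3.4).

For (b), let $S$ be good with $\chi_S(x)\ne0$, and suppose that $z\in S$. Since $z\in V_k$ and $|S|\le k$, the point $z$ cannot lie on a cycle or doubled edge inside $S$. Hence it lies on the same path as $x$, fewer than $k$ steps away. Since $x\in V_k$, these steps are edges of $\Gamma$, a contradiction. So the pair $xz$ leaves every set that contributes to $h(x)$, and Lemma 2.3 gives (b). ∎

### 3.4 Counting long components

Let $D_{R,k}$ be the set of $x\in V_k$ that are within distance $R$ of a point of $V_k$ in another component of $\Gamma$.

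**Lemma 3.5.** *For all $R,\delta>0$ there is $k$ such that $\mathsf E|D_{R,k}|\le\delta w^d+o(w^d)$.*

*Proof.* Fix $J$ and $k\ge2^{J+1}$, and write $D=D_{R,k}$. Take $\ell$ from Lemma 3.3 and $h$ from Lemma 3.4. Then $|h|\le R$ on $D$.

Let $p(x)$ be the fraction of $j\in\{1,\dots,\ell\}$ with $\tau^jx\in D$. Then $\sum_xp(x)=|D|$, and $p(x)>0$ implies $x\in V_{2^J}$.

By Lemma 3.4(a), all but at most $\ell\mathcal E_k$ points $x$ satisfy
$$\sum_{i=0}^{\ell-1}|g(\tau^ix)-h(\tau^ix)+h(\tau^{i+1}x)|\le1 .$$
For such $x$ we have $|g_j(x)-g_{j'}(x)|\le2R+1$ whenever $\tau^jx$ and $\tau^{j'}x$ are in $D$. The term of $x$ in (3.1) is therefore at least $e^{-(2R+1)^2/2}p(x)^2$. Hence
$$\mathsf E\sum_xp(x)^2\le e^{(2R+1)^2/2}\varepsilon_Jw^d+2^J\,\mathsf E\mathcal E_k .$$
By the Cauchy–Schwarz inequality, $(\mathsf E|D|)^2\le(w^d+1)\,\mathsf E\sum_xp(x)^2$. Choose $J$ large, and then $k$ large. ∎

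*Proof of Theorem 3.1.* Fix $R$ and $\delta$, take $k$ from Lemma 3.5, and let $w\ge6R$. Consider the layers
$$\{x:\ w/6+(j-1)R<\|x\|_\infty<w/6+jR\},\qquad 1\le j\le\lfloor w/(3R)\rfloor .$$
Every long component crosses every layer. It either has a vertex in the layer, or crosses it within a single edge, along a length of at least $R$.

We count the pairs consisting of a long component and a layer. There are at least $Nw/(6R)$ of them. By Lemma 2.1(b), at most $C(w/R)^d$ pairs are crossed within a single edge. For each other pair, choose one vertex of the component in the layer. The chosen vertices are distinct points of $X$, and they are of three kinds.

- *Vertices outside $V_k$.* A cycle of $\Gamma$ lies in $\Lambda$ and is not long. Each such vertex therefore lies on a path component of $\Gamma$, possibly a single point, whose ends are in $X_{\rm out}\cup X'_{\rm out}$. Each path has at most $4k$ vertices outside $V_k$. So there are at most $4k(|X_{\rm out}|+|X'_{\rm out}|)$ vertices of this kind.
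- *Vertices in $D_{R,k}$.* There are at most $|D_{R,k}|$ of these.
- *Vertices in $V_k\setminus D_{R,k}$.* Cover $\Lambda$ by $C(w/R)^d$ cubes of diameter at most $R$. Within one cube, all these vertices belong to one component, and the cube meets at most two layers. So there are at most $C(w/R)^d$ of them.

Lemmas 3.2 and 3.5 now give
$$\mathsf EN\le\big(CR^{1-d}+6R\delta+o(1)\big)w^{d-1}.$$
Let $w\to\infty$, then $\delta\to0$, and then $R\to\infty$. ∎

## 4. The cost of a cut

**Theorem 4.1.** *There is $\gamma=\gamma_d\in(0,\infty)$ with the following property. If a hyperplane $\Pi$ divides a polytope $\Omega$ into polytopes $\Omega^+$ and $\Omega^-$, then, as $L\to\infty$,*
$$F(L\Omega^+)+F(L\Omega^-)-F(L\Omega)=2\gamma\,|\Omega\cap\Pi|_{d-1}L^{d-1}+o(L^{d-1}).$$

Since $F$ is invariant under isometries, we may take $\Pi=\{x_1=0\}$. For an interval $I$, write $\Omega_I=L\Omega\cap\{x_1\in I\}$ and $F_I=F(\Omega_I)$.

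### 4.1 Inclusion–exclusion with a wide overlap

**Lemma 4.2.** *There are numbers $\delta_\Omega(w)$, tending to zero as $w\to\infty$, with the following property. For fixed $-\infty\le a\le s<t\le b\le\infty$, with $s,t$ finite and $t-s\ge w$,*
$$\limsup_{L\to\infty}L^{1-d}\big|F_{[a,b]}+F_{[s,t]}-F_{[a,t]}-F_{[s,b]}\big|\le\delta_\Omega(w).$$

*Proof.* Let $A_-,A_0,A_+$ be the sets of Poisson points in $\Omega_{[a,s)},\Omega_{[s,t]},\Omega_{(t,b]}$. Let $(A,A')$ be one of the two pairs
$$(A_-\cup A_0,\ A_0\cup A_+),\qquad(A_-\cup A_0\cup A_+,\ A_0).$$
Taking the symmetric difference of both sets with $A_+$ turns each pair into the other. It therefore suffices to bound from above the expectation of
$$\Delta=f(A\triangle A_+)+f(A'\triangle A_+)-f(A)-f(A').$$

Let $M,M'$ be optimal matchings of $A,A'$. Apart from at most two unmatched points, the ends of the paths of $M\triangle M'$ are exactly the points of $A_-\cup A_+$. Let $\Pi_0=\{x_1=(s+t)/2\}$.

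We form a chain $\mathcal C$ as follows. Include every path with both ends to the right of $\Pi_0$. For each path with ends on opposite sides, choose a *cut point* where it meets $\Pi_0$, and include the part from that point to the right end. Let $Z$ be the set of cut points, counted modulo two. Up to two points, the boundary of $\mathcal C$ is $A_+\triangle Z$.

Move each segment of $\mathcal C$ from the matching that contains it to the other one. This preserves the total length. Up to two points, the resulting chains have boundaries $A\triangle A_+\triangle Z$ and $A'\triangle A_+\triangle Z$. By (2.2),
$$\Delta\le2f(Z)+C_\Omega L.\tag{4.1}$$

To count the cut points, tile $\Pi_0$ by $(d-1)$-dimensional cubes of side $w/3$. To each tile attach the concentric $d$-dimensional cube $\Lambda$ of side $w$. At most $C_\Omega(L/w)^{d-1}$ tiles meet $L\Omega$. Put $\varepsilon(w)=\sup_{Y,Y'}\mathsf EN/w^{d-1}$, which tends to zero by Theorem 3.1.

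Suppose that $\Lambda\subset L\Omega$. Then $A$ and $A'$ both agree with $\mathcal P$ in $\Lambda$. A path from $A_-$ to $A_+$ whose cut point lies in the tile is a long component for $\Lambda$. Conditionally on the points outside $\Lambda$, the expected number of these paths is at most $\varepsilon(w)w^{d-1}$.

Since $\Pi$ meets the interior of $\Omega$, only $o(L^{d-1})$ other tiles meet $L\Omega$. An edge through such a tile either has an endpoint in $\Lambda$ or meets $\Lambda$ in length at least $w/3$. By Lemma 2.1(b), the tile contains at most $2|\mathcal P\cap\Lambda|+C$ cut points.

Altogether, $\mathsf E|Z|\le C_\Omega\varepsilon(w)L^{d-1}+o(L^{d-1})$. The set $Z$ lies in a $(d-1)$-dimensional cube of side $C_\Omega L$. By (2.3) and Jensen's inequality,
$$\mathsf Ef(Z)\le C_\Omega\,\varepsilon(w)^{(d-2)/(d-1)}L^{d-1}+o(L^{d-1}).$$
Since $d\ge3$, the exponent is positive and $L=o(L^{d-1})$. The lemma follows from (4.1). ∎

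### 4.2 The limiting cost per unit area

Slabs of fixed width obey a first-order law in $d-1$ dimensions.

**Lemma 4.3.** *For each $w>0$ there is $\mu(w)<\infty$, independent of $\Omega$, such that $L^{1-d}F_{[s,s+w]}\to\mu(w)|\Omega\cap\Pi|_{d-1}$ for every fixed $s$.*

The proof is in Appendix A.

*Proof of Theorem 4.1.* Write $\approx$ for equality up to an error of at most $(\delta_\Omega(w)+o(1))L^{d-1}$. Lemma 4.2 gives
$$\begin{aligned}
F_{\mathbb R}+F_{[-w,w]}&\approx F_{(-\infty,w]}+F_{[-w,\infty)},\\
F_{(-\infty,w]}+F_{[-w,0]}&\approx F_{(-\infty,0]}+F_{[-w,w]},\\
F_{[-w,\infty)}+F_{[0,w]}&\approx F_{[0,\infty)}+F_{[-w,w]}.
\end{aligned}$$
Add the three relations and apply Lemma 4.3. This yields
$$\limsup_{L\to\infty}\left|\frac{F(L\Omega^+)+F(L\Omega^-)-F(L\Omega)}{L^{d-1}}-\big(2\mu(w)-\mu(2w)\big)|\Omega\cap\Pi|_{d-1}\right|\le3\delta_\Omega(w).$$
The fraction does not depend on $w$. Letting $w\to\infty$ shows that it has a finite limit as $L\to\infty$, and that $2\mu(w)-\mu(2w)$ converges. Call the latter limit $2\gamma$. It does not depend on $\Omega$ or $\Pi$.

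It remains to show that $\gamma>0$. Place at least $c_\Omega L^{d-1}$ disjoint balls $B(z,3)\subset L\Omega$ with centers on $\Pi$. In each ball, fix a translate of the same pattern of $q$ points $p_1,\dots,p_q\in\Pi\cap B(z,1/2)$, at mutual distances at least $\sigma=cq^{-1/(d-1)}$. Put $\eta=\min(\sigma/4,1/q)$, with $q$ large.

Call the ball *special* if it contains exactly $2q$ Poisson points, one on each side of $\Pi$ within distance $\eta$ of each $p_j$. This event has a positive probability that does not depend on $L$.

Take optimal matchings of the two halves, and consider a special ball. By Lemma 2.1(b), in each half at most $n_0=n_0(d)$ of its $q$ points are unmatched or matched outside the ball. The edges inside the ball therefore have total length at least $(q-n_0)\sigma/2$.

Rematch the endpoints of these edges, pairing the two points near $p_j$ whenever both are available. This costs at most $2\eta q+2n_0$. Since $q\sigma\to\infty$, the saving is at least one for a large fixed $q$.

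Savings in different balls add, and joining the two unmatched points, if present, costs at most $C_\Omega L$. The expected loss from the cut is thus at least $c_\Omega L^{d-1}$ for large $L$. Hence $\gamma>0$. ∎

## 5. Asymptotics

### 5.1 Poisson samples

We need the classical bound on the error, in a form that is uniform over polytopes.

**Lemma 5.1.** *If a polytope $\Omega$ has at most $q$ facets and diameter at most $r$, where $r\ge1$, then $|F(\Omega)-\beta|\Omega||\le C_qr^{d-1}$.*

The proof is in Appendix A.

**Theorem 5.2.** *For every $d\ge3$ and every convex polytope $\Omega\subset\mathbb R^d$, as $L\to\infty$,*
$$\mathsf Ef(\mathcal P\cap L\Omega)=\beta|\Omega|L^d+\gamma\operatorname{Per}(\Omega)L^{d-1}+o(L^{d-1}).$$

*Proof.* Define
$$\Phi_L(\Omega)=L^{1-d}\big(F(L\Omega)-\beta|\Omega|L^d\big)-\gamma\operatorname{Per}(\Omega).$$
A cut increases the total surface area by $2|\Omega\cap\Pi|_{d-1}$. Theorem 4.1 therefore gives
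$$\Phi_L(\Omega)=\Phi_L(\Omega^+)+\Phi_L(\Omega^-)+o(1).\tag{5.1}$$
By Lemma 5.1, a polytope with at most $q$ facets satisfies
$$\limsup_{L\to\infty}|\Phi_L(\Omega)|\le C_q\operatorname{diam}(\Omega)^{d-1}.\tag{5.2}$$

*Boxes.* Let $B$ be a rectangular box. Cutting $2B$ into $2^d$ translates of $B$ gives
$$2^{d-1}\Phi_{2L}(B)=\Phi_L(2B)=2^d\Phi_L(B)+o(1).$$
Thus $\limsup|\Phi_L(B)|$, which is finite, equals half of itself. So $\Phi_L(B)\to0$.

*Columns.* A hyperplane through the center of a box divides it into two congruent parts. By (5.1), $\Phi_L\to0$ on each part.

Now let $Q\subset\mathbb R^{d-1}$ be a cube, and let $u<v$ be affine functions on $Q$. Their graphs divide a tall box over $Q$ into the column $\{u\le x_d\le v\}$ and two end pieces. Each end piece is half of a box cut through its center. Hence $\Phi_L\to0$ on the column.

*General polytopes.* Choose coordinates so that no facet of $\Omega$ is parallel to the $x_d$ axis. The upper and lower boundaries of $\Omega$ are then graphs of Lipschitz functions, which agree on the boundary of the projection of $\Omega$. Cut $\Omega$ by the hyperplanes $x_j\in\eta\mathbb Z$, $j<d$.

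If a base cube misses the projections of all $(d-2)$-dimensional faces, its piece is a column as above. There are at most $C_\Omega\eta^{2-d}$ other pieces. Each of them either has diameter at most $C_\Omega\eta$, or is divided by horizontal cuts into a box and at most two polytopes of such diameter. All these polytopes have at most $C_\Omega$ facets. By (5.1) and (5.2),
$$\limsup_{L\to\infty}|\Phi_L(\Omega)|\le C_\Omega\,\eta^{2-d}\eta^{d-1}=C_\Omega\eta .$$
Let $\eta\to0$. ∎

### 5.2 Fixed sample sizes

**Theorem 5.3.** *Let $d\ge3$, and let $X_1,X_2,\dots$ be independent uniform points in a convex polytope $\Omega\subset\mathbb R^d$. Then*
$$\mathsf Ef(\{X_1,\dots,X_n\})=\beta|\Omega|^{1/d}n^{1-1/d}+\gamma\operatorname{Per}(\Omega)|\Omega|^{2/d-1}n^{1-2/d}+o(n^{1-2/d}).$$

*Proof.* Let $e_n$ be the left side minus the two main terms, with $e_0=0$. Let $N_\lambda$ be Poisson with mean $\lambda$. For $0<\alpha<1$ we have $\mathsf EN_\lambda^\alpha=\lambda^\alpha+O(\lambda^{\alpha-1})$. Theorem 5.2, rescaled with $\lambda=|\Omega|L^d$, therefore gives
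$$\mathsf Ee_{N_\lambda}=o(\lambda^{1-2/d}).\tag{5.3}$$
By (2.2) and (2.3), $|e_j-e_n|\le C_\Omega|j-n|^{1-1/d}$. Hence
$$|e_n-\mathsf Ee_{N_n}|\le C_\Omega n^{(d-1)/(2d)},$$
which proves the theorem for $d\ge4$.

For $d=3$, this bound gives $e_n=O(n^{1/3})$. Interpolate $e$ linearly, extend it by zero to negative arguments, and put $\varphi_n(t)=n^{-1/3}e_{n+t\sqrt n}$. These functions are bounded at zero and uniformly Hölder continuous with exponent $2/3$.

Let $\varphi$ be a locally uniform subsequential limit. For $\lambda=n+t\sqrt n$, the variable $(N_\lambda-n)/\sqrt n$ has bounded second moment and converges in law to $t+G$, with $G$ standard normal. So (5.3) gives $\mathsf E\varphi(t+G)=0$ for every $t$. The normal location family is complete and $\varphi$ is continuous, so $\varphi=0$. Thus $\varphi_n(0)\to0$. ∎

**Remark 5.4.** For the unit cube, the second term is $2d\gamma\,n^{1-2/d}$. Since $\gamma>0$, the classical order $n^{1-2/d}$ of the error cannot be improved. Also, of two polytopes with equal volume, the one with smaller surface area has the shorter expected matching for all large $n$.

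## 6. Conclusion

In every dimension $d\ge3$, the expected length of the minimum matching has a second-order term. It depends on the polytope only through its volume and surface area. The constant $\gamma$ is half the limiting cost per unit area of a cut.

The proof gives no explicit value for $\gamma$ and no rate for the remainder, and it does not treat curved boundaries. It also leaves the plane open. In dimensions three and higher, a sparse set of cut points on a hyperplane can be paired at a cost negligible compared with the area. A sparse set of points on a line need not have this property, so Lemma 4.2 would need a further argument when $d=2$.

## Appendix A. Proofs of the auxiliary estimates

**Proof of Lemma 4.3.** For $D\subset\mathbb R^{d-1}$, put $G(D)=F([0,w]\times D)$. By projection and (2.3), any $n$ points of $[0,w]\times LD$, with $D$ bounded, can be matched at cost at most
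$$C_DL\,n^{1-1/(d-1)}+wn.\tag{A.1}$$
Hence $\mu(w)=\liminf_{r\to\infty}r^{1-d}G([0,r]^{d-1})$ is finite.

Let $D$ be bounded with null boundary. Then $LD$ is the union of at most $|D|_{d-1}(L/r)^{d-1}$ cubes of side $r$ and a remainder of volume $o(L^{d-1})$. Match optimally over each cube, and match all leftover points using (A.1). For $r\ge1$, this gives
$$\limsup_{L\to\infty}L^{1-d}G(LD)\le|D|_{d-1}\,r^{1-d}G([0,r]^{d-1})+C_{D,w}r^{2-d}.$$
Letting $r\to\infty$ along a suitable sequence bounds the upper limit by $\mu(w)|D|_{d-1}$. When $D$ is a cube, the limit therefore exists and equals this value.

For general $D$, take a cube $D'\supset D$. By (2.2),
$$G(LD')\le G(LD)+G(L(D'\setminus D))+O(L),$$
which gives the corresponding lower bound.

Finally, $\Omega_{[s,s+w]}$ and $[s,s+w]\times L(\Omega\cap\Pi)$ have a symmetric difference of volume $o(L^{d-1})$. By (2.2) and (A.1), their values of $F$ differ by $o(L^{d-1})$. ∎

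**Proof of Lemma 5.1.** Let $X=\mathcal P\cap[0,T]^d$, with optimal matching $M$. For $z\in\mathbb R^d$, let $\lambda(z)$ be the length of $M$ inside $\Omega+z$. Let $Z(z)$ be the set of points where $M$ crosses the boundary of $\Omega+z$.

For almost every $z$, the part of $M$ inside $\Omega+z$ is a chain whose boundary is $(X\cap(\Omega+z))\cup Z(z)$, up to one point. By Lemma 2.1(a), its length equals the value of $f$ on its boundary. Thus (2.2), the bound (2.3) on each facet, and Young's inequality give
$$|\lambda(z)-f(X\cap(\Omega+z))|\le f(Z(z))+Cr\le C_q\big(r^{d-1}+|Z(z)|\big).$$
Integrate over those $z$ for which $\Omega+z$ meets $[0,T]^d$. This set has volume $T^d+o(T^d)$. We have
$$\int\lambda(z)\,dz=|\Omega|f(X),\qquad\int|Z(z)|\,dz\le\operatorname{Per}(\Omega)f(X),$$
and $\int\mathsf Ef(X\cap(\Omega+z))\,dz=T^dF(\Omega)+o(T^d)$. Take expectations, divide by $T^d$, and let $T\to\infty$. The lemma follows from (2.1) and $\operatorname{Per}(\Omega)\le C_qr^{d-1}$. ∎
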